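\documentclass[11pt]{amsart}
\usepackage[text={420pt,650pt},centering]{geometry}
\usepackage{amssymb,amsmath}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{proposition}{Proposition}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}
\numberwithin{proposition}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\ep}{\varepsilon}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\dk}{\mathsf{d_K}}
\newcommand{\TW}{\mathsf{TW}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\sfa}{\mathsf{a}}
\newcommand{\sfb}{\mathsf{b}}
\newcommand{\av}[1]{\langle #1\rangle}
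\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Ai}{Ai}
\DeclareMathOperator{\He}{He}

\begin{document}

\title[Optimal Tracy-Widom Rate for Sample Covariance Matrices]{The Optimal Rate of Convergence to the Tracy-Widom Law for Sample Covariance Matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the largest eigenvalue of a real sample covariance matrix $X^*X$ is within Kolmogorov distance $O(N^{-2/3})$ of the Tracy-Widom law, once the usual centering is corrected by the fourth cumulant of the entries. The best previous bound was $N^{-1/3+\ep}$, and the exponent $2/3$ cannot be raised. For i.i.d.\ entries with a finite fourth moment and $0<\gamma\le 2/3$, the rate $N^{-\gamma}$ is attained if and only if the entries have tails $O(u^{-4-2\gamma})$.

The proof combines an iterated Lindeberg replacement with a bound on the characteristic function of a regularized largest singular value. It allows discrete and asymmetric entries.
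\end{abstract}

\maketitle

\section{Introduction}
\subsection{Overview and main results}
The largest eigenvalue of a sample covariance matrix has Tracy-Widom fluctuations. This was shown for the real Wishart ensemble in \cite{Johnstone}, for general entries in \cite{PY}, and under a necessary and sufficient tail condition in \cite{DY}. For Gaussian entries the rate of convergence is $N^{-2/3}$ on half-lines $[r_0,\infty)$, by El Karoui \cite{EK} in the complex case and by Ma \cite{Ma} for real nonsquare matrices whose smaller dimension is even. For general entries, Wang \cite{Wang} obtained the rate $N^{-2/9+\ep}$ by the dynamical method of \cite{Bourgade}. Schnelli and Xu \cite{SX} improved it to $N^{-1/3+\ep}$ on half-lines, assuming that all moments are finite, and they expected the exponent $1/3$ to be optimal in general. We prove that the error of order $N^{-1/3}$ is a deterministic shift, that the rate after removing it is $N^{-2/3}$, and we determine the tails for which this rate holds.

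Let $X=(x_{ij})$ be an $M\times N$ matrix with independent real entries such that
\begin{equation}\label{e.A1}
x_{ij}=M^{-1/2}q_{ij},\qquad \E q_{ij}=0,\qquad \E q_{ij}^2=1,\qquad N\le M\le C_0N,
\end{equation}
for a constant $C_0$. Up to transposition, this covers all bounded aspect ratios. We also assume that, for some fixed $\gamma\in(0,2/3]$,
\begin{equation}\label{e.A2}
\P(|q_{ij}|>u)\le C_0u^{-4-2\gamma}\qquad\text{for all }u>0.
\end{equation}
Denote by $\lambda_1\le\dots\le\lambda_N$ the eigenvalues of $X^*X$, and put
$$\xi:=\frac NM,\quad \lambda_+:=(1+\sqrt\xi)^2,\quad h:=\Big(\frac1{\sqrt M}+\frac1{\sqrt N}\Big)^{2/3},\quad \kappa:=\frac1{MN}\sum_{i,j}(\E q_{ij}^4-3).$$
Thus $h$ is of order $N^{-1/3}$. We normalize the largest eigenvalue as
$$T_N:=h\sqrt{MN}\Big(\frac{\lambda_N}{\lambda_+}-1\Big)-\Big(\kappa-\frac12\Big)h .$$
The first term is the classical normalization. The second amounts to centering $M\lambda_N$ at $(\sqrt{M+\kappa-1/2}+\sqrt{N+\kappa-1/2})^2$, up to $O(N^{-1})$. Let $\TW$ be the Tracy-Widom law for $\beta=1$, with distribution function $F_1$, and let $\dk$ be the Kolmogorov distance, in which the supremum runs over the whole real line.

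\begin{theorem}\label{t.Rate}
Under \eqref{e.A1} and \eqref{e.A2}, there is $C=C(C_0,\gamma)$ such that
$$\dk(T_N,\TW)\le CN^{-\gamma}.$$
In particular $\dk(T_N,\TW)\le CN^{-2/3}$ if the moments $\E|q_{ij}|^{16/3}$ are uniformly bounded.
\end{theorem}

We also identify how the entries affect the term of order $N^{-2/3}$. Let $F_{M,N}$ be the distribution function of $T_N$ for Gaussian entries.

\begin{theorem}\label{t.Expansion}
Under \eqref{e.A1} and \eqref{e.A2}, there are $c,c_0,C>0$, depending only on $C_0$ and $\gamma$, such that
$$\sup_{r\in\R}\Big|\P(T_N\le r)-F_{M,N}(r)-\frac{\kappa h^2}{2}F_1''(r)\Big|\le CN^{-\gamma-c}+\sum_{i,j}\P(|q_{ij}|>c_0\sqrt N).$$
\end{theorem}

These results are sharp in the exponent, in the tail condition and in the centering.

\begin{corollary}\label{c.Sharp}
Fix a sequence $M=M(N)\in[N,C_0N]$. Let the $q_{ij}$ be copies of a fixed variable $q$ with mean $0$, variance $1$ and $\E q^4<\infty$, and set
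$$D_N:=\inf_{\mu\in\R,\ \sigma>0}\dk\big((\lambda_N-\mu)/\sigma,\TW\big).$$
\begin{enumerate}
\item[(i)] For $0<\gamma\le2/3$, we have $D_N=O(N^{-\gamma})$ if and only if $\P(|q|>u)=O(u^{-4-2\gamma})$.
\item[(ii)] Among the laws with $\E|q|^{16/3}<\infty$, the bound $D_N=o(N^{-2/3})$ can hold for at most one value of $\E q^4$.
\item[(iii)] If $\E|q|^{14/3}<\infty$, the classical normalization satisfies
$$\dk\big(h\sqrt{MN}(\lambda_N/\lambda_+-1),\TW\big)=\big|\E q^4-\tfrac72\big|\,h\max F_1'+o(N^{-1/3}).$$
\end{enumerate}
\end{corollary}

The proof has three steps: (i) an expansion around the Wishart ensemble for test functions on a scale slightly larger than $N^{-1}$; (ii) a bound on the characteristic function at higher frequencies, which takes us below the scale $N^{-4/3}$ that the rate $N^{-2/3}$ requires; (iii) the rate for the Wishart ensemble itself, for all dimensions and on the whole line.

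Several ingredients come from earlier work. A shift of the edge by the fourth cumulant, and a Gaussian correction to its fluctuation, are known for sparse matrices \cite{HLS,HLY}. In step (i), the repeated comparison and the gain from indices of odd degree are variants of ideas in \cite{SX}. Smooth substitutes for extreme eigenvalues are used in \cite{LLM}, and group averages of Hermite polynomials in \cite{KMW}. Step (ii) uses a Bernoulli decomposition as in \cite{AGKW}, together with an argument from local limit theorems for subgraph counts \cite{Berkowitz,SS}. Step (iii) rests on a superposition identity \cite{FR} and on the Laguerre asymptotics and operator splitting of \cite{EK}. Large entries are treated separately in the spirit of \cite{LY,DY}.

\begin{remark}
We treat only real matrices with identity population. We bound $F_{M,N}-F_1$ but do not compute its leading term, so the exceptional value in Corollary \ref{c.Sharp}(ii) is neither identified nor excluded. An expansion of this difference is derived in \cite{Bornemann} under additional hypotheses.
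\end{remark}

Section \ref{s.Prelim} collects the a priori estimates. Steps (i) and (ii) are carried out in Section \ref{s.Comparison} for truncated entries. Section \ref{s.Rate} contains step (iii) and combines the three steps. In Section \ref{s.Tails} we remove the truncation and prove the results stated above.

\subsection{Notations}
We write $A\lesssim B$ or $A=O(B)$ if $|A|\le CB$, where $C$ may depend on $C_0$, $\gamma$ and fixed integers such as orders of derivatives. We write $A\sim B$ if $A\lesssim B\lesssim A$, and we always take $N$ large. A quantity is \emph{negligible} if it is $O(N^{-D})$ for every $D$. An event holds \emph{with overwhelming probability} if its complement has negligible probability. We fix
$$a:=\frac{\gamma}{100},\quad \ep:=\frac a{100},\quad \beta:=N^{1-a},\quad \ell:=N^{-1+a/2},\quad \Psi:=N^{-a+\ep},\quad \delta:=N^{-\gamma-a/4}.$$

The singular values are $s_k=\sqrt{\lambda_k}$, and $s_+=1+\sqrt\xi$. The letter $W$ stands for the Gaussian matrix satisfying \eqref{e.A1}. A function $\Phi$ of an $M\times N$ matrix is \emph{invariant} if $\Phi(UYV)=\Phi(Y)$ for all orthogonal $U,V$.

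A position $e=(i,j)$ is regarded as an edge between row $i$ and column $j$, and $\partial_e$ is the derivative in that entry. A multi-index $\alpha=(\alpha_e)$ is then a bipartite multigraph without isolated vertices. We denote by $m(\alpha)$ its number of connected components, and by $o(\alpha)$ its number of rows of odd degree, counted with multiplicities.

\section{Preliminaries}\label{s.Prelim}
\subsection{Local law and regular matrices}
A random $M\times N$ matrix $Y$ is \emph{admissible} if its entries are independent and centered with variance $M^{-1}$, each of them is either Gaussian or bounded by $2N^{-3a}$, and
$$\E y_e^4\lesssim N^{-2},\qquad \E y_e^6\lesssim N^{-2-\gamma-2a}.$$
This class contains $W$. It is closed under changing signs of entries and under replacing entries by Gaussian ones. Put
$$\widetilde H:=\begin{pmatrix}0&Y^*\\ Y&0\end{pmatrix},\qquad G(z):=(\widetilde H-z)^{-1}.$$

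We use the local law for entries with bounded support; see \cite[Section 3]{DY}, \cite[Section 3]{Yang} and, for entries that are not identically distributed, the supplement of \cite{DY2}. In terms of singular values it gives the following. Let $z=E+\ii\eta$ with $|E-s_+|\le c$ and $\beta^{-1}\le\eta\le c$, and let $\varkappa=|E-s_+|+\eta$. There is a bounded deterministic diagonal matrix $\Pi(z)$ with $\im\Pi_{uu}\lesssim\sqrt\varkappa$, and $\im\Pi_{uu}\sim\sqrt\varkappa$ if $E\le s_+$. For admissible $Y$, with overwhelming probability and for all such $z$,
\begin{equation}\label{e.LocalLaw}
\max_{u,v}|G_{uv}-\Pi_{uv}|\le N^{\ep/2}\Big(N^{-3a}+\frac{\varkappa^{1/4}}{\sqrt{N\eta}}+\frac1{N\eta}\Big),\qquad s_N\le s_++N^{-5a}.
\end{equation}
For $W$ we also use rigidity and the averaged law \cite{BEKYY}. With overwhelming probability, for all $z$ near $\lambda_+$ with $\im z\ge\beta^{-1}$,
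\begin{equation}\label{e.Rigidity}
|s_N-s_+|\le N^{-2/3+\ep/2},\qquad\Big|\frac1N\sum_k\frac1{\lambda_k-z}-m_{\mathsf{MP}}(z)\Big|\le\frac{N^\ep}{N\im z}.
\end{equation}
Here the Marchenko-Pastur transform satisfies $m_{\mathsf{MP}}(z)=\frac{1-\xi-\lambda_+}{2\xi\lambda_+}+O(|z-\lambda_+|^{1/2})$.

Fix a large constant $C_1$. A deterministic matrix is \emph{regular} if $s_N\ge1/2$ and, at the point $z_0:=s_N+\ii/\beta$,
$$|G_{uu}(z_0)|\le C_1,\qquad \im G_{uu}(z_0)\le\Psi,\qquad |G_{uv}(z_0)|\le\Psi\quad\text{for all }u\ne v.$$

\begin{lemma}\label{l.Regular}
Fix $k$ and let $Y$ be admissible. With overwhelming probability, every matrix obtained from $Y$ by replacing at most $k$ entries with numbers in $[-2N^{-3a},2N^{-3a}]$ is regular.
\end{lemma}
\begin{proof}
We work on the event that \eqref{e.LocalLaw} holds and all entries are bounded by $2N^{-3a}$. At $z=s_+-\frac12N^{-2a}+\ii N^{-1/2}$ we have $\im G_{uu}\sim N^{-a}$. If $s_N\le s_+-N^{-2a}$, this quantity would be at most $4N^{-1/2+4a}$. Hence $|s_N-s_+|\le N^{-2a}$.

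For $|E-s_+|\le2N^{-2a}$ and $\eta=\beta^{-1}$, the error in \eqref{e.LocalLaw} and $\im\Pi_{uu}$ are both $O(N^{-a+\ep/2})$. The replacement moves $s_N$ by $O(N^{-3a})$. By the resolvent identity it also moves each $G_{uv}(E+\ii/\beta)$ by $O(N^{-3a})$. The claim follows.
\end{proof}

\subsection{Regularization of the largest singular value}
Let $Z_\beta:=\tr e^{\beta\widetilde H}$, and define the smooth invariant functions
$$\Lambda^+:=\beta^{-1}\log Z_\beta,\qquad \Lambda^-:=\beta^{-1}\log(Z_{2\beta}/Z_\beta).$$
From now on $\Lambda$ denotes either one. Since $e^{2\beta s_N}\le Z_{2\beta}\le e^{\beta s_N}Z_\beta$, we have
\begin{equation}\label{e.Sandwich}
\Lambda^-\le s_N\le\Lambda^+,\qquad |\Lambda-s_N|\le\beta^{-1}\log\big(1+(M+N)e^{-\beta(s_N-s_{N-1})}\big).
\end{equation}

\begin{lemma}\label{l.Derivatives}
Let $\alpha\ne0$. At every matrix, $|\partial^\alpha\Lambda|\lesssim N^{|\alpha|}$. At a regular matrix,
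\begin{equation}\label{e.Derivatives}
|\partial^\alpha\Lambda|\lesssim\beta^{-1}\Psi^{m(\alpha)},\qquad\sum_e(\partial_e\Lambda)^2\gtrsim N^{-2\ep}.
\end{equation}
Moreover, changing one entry of a regular matrix by at most $(5C_1)^{-1}$ changes $s_N$ by at most $\beta^{-1}$.
\end{lemma}
\begin{proof}
Let $\Gamma$ be the boundary of the $1$-neighborhood of $(-\infty,0]$, and put $z=s_N+\zeta/\beta$ for $\zeta\in\Gamma$. Let $\Delta_e=\partial_e\widetilde H$. Differentiating the Cauchy integral for $\partial_{e_1}Z_\beta=\beta\tr\Delta_{e_1}e^{\beta\widetilde H}$ gives
\begin{equation}\label{e.Contour}
\partial_{e_1}\cdots\partial_{e_k}Z_\beta=\frac{(-1)^ke^{\beta s_N}}{2\pi\ii}\sum_\pi\int_\Gamma e^\zeta\tr\big(G\Delta_{e_1}G\Delta_{e_{\pi(2)}}\cdots G\Delta_{e_{\pi(k)}}\big)\dd\zeta,
\end{equation}
where $G=G(z)$ and $\pi$ runs over the permutations of $\{2,\dots,k\}$. Each trace is a sum of $2^k$ products of $k$ entries of $G$. As $\|G\|\le\beta$ and $e^{\beta s_N}\le Z_\beta$, we get $|\partial^\alpha Z_\beta|\lesssim\beta^{|\alpha|}Z_\beta$. The same holds for $Z_{2\beta}$, and the first claim follows.

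Now let the matrix be regular. For $x\le0$ we have $|\ii-x|\le(2+|\zeta|)|\zeta-x|$. The spectral decomposition and Cauchy-Schwarz therefore give
\begin{equation}\label{e.Transfer}
|G_{uv}(z)-G_{uv}(z_0)|\le(2+|\zeta|)^2\big(\im G_{uu}(z_0)\im G_{vv}(z_0)\big)^{1/2}\le(2+|\zeta|)^2\Psi.
\end{equation}
If $m(\alpha)\ge2$, every product in \eqref{e.Contour} passes from one component to another at least $m(\alpha)$ times, each time through an off-diagonal entry. If $m(\alpha)=1$, we subtract the value of the trace at $z_0$, which is allowed because $\int_\Gamma e^\zeta\dd\zeta=0$. In both cases \eqref{e.Transfer} yields $|\partial^\alpha Z_\beta|\lesssim\Psi^{m(\alpha)}Z_\beta$, and likewise for $Z_{2\beta}$. Splitting $\alpha$ into parts does not decrease the total number of components. So the chain rule gives the first bound in \eqref{e.Derivatives}.

For the second bound, differentiate in the direction of the product of the top singular vectors. This direction has unit Hilbert-Schmidt norm and moves only $s_N$. Since $Z_\beta=M-N+2\sum_k\cosh\beta s_k$ and $Z_{2\beta}\le e^{\beta s_N}Z_\beta$, the derivative of $\Lambda^\pm$ is at least $e^{\beta s_N}/(2Z_\beta)$. The inequality $e^x\lesssim(1+x^2)^{-1}$ for $x\le0$ shows that
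$$e^{-\beta s_N}Z_\beta\lesssim\beta^{-1}\im\tr G(z_0)\lesssim N^\ep.$$

Finally, let $R=-G(s_N+\beta^{-1})$. This matrix is positive, and $R_{uu}\le2C_1$ by \eqref{e.Transfer}. Hence $\|R^{1/2}\Delta_eR^{1/2}\|\le4C_1$, so $\widetilde H+t\Delta_e<s_N+\beta^{-1}$ for $|t|\le(5C_1)^{-1}$. The top unit eigenvector $v$ of $\widetilde H$ satisfies $v_u^2\le\beta^{-1}\im G_{uu}(z_0)\le\Psi/\beta$. Using it as a test vector shows that $s_N$ decreases by at most $2|t|\Psi/\beta$.
\end{proof}

\subsection{Two estimates for the Wishart ensemble}
\begin{lemma}\label{l.Repulsion}
Let $\rho=N^{-1+2a}$. For every $E\in\R$,
$$\P\big(s_{N-1}(W),s_N(W)\in[E-\rho,E+\rho]\big)\lesssim N^{-9/10}.$$
\end{lemma}
\begin{proof}
Let $\eta=N^{-2/3+\ep}$. By \eqref{e.Rigidity} it suffices to bound the probability that $\lambda_{N-1}$ and $\lambda_N$ lie in a given interval $I\subset[\lambda_+-\eta,\lambda_++\eta]$ of length $O(\rho)$. Given the other eigenvalues, this pair has density proportional to $(y-x)w(x)w(y)$ on $\lambda_{N-2}<x<y$, where
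$$w(x)=x^{(M-N-1)/2}e^{-Mx/2}\prod_{k\le N-2}(x-\lambda_k).$$
With overwhelming probability, for all $x>\lambda_{N-2}$ with $|x-\lambda_+|\le2\eta$, \eqref{e.Rigidity} gives
$$\sum_{k\le N-2}\frac1{x-\lambda_k}\ge\operatorname{Re}\sum_{k\le N}\frac1{x+\ii\eta-\lambda_k}-\frac2\eta\ge\frac M2-\frac{M-N}{2\lambda_+}-CN\sqrt\eta .$$
Thus $(\log w)'(x)\ge-CN^{2/3+\ep/2}$ for these $x$, and we condition on $\lambda_1,\dots,\lambda_{N-2}$ for which this holds. Let $I'$ be the interval of length $N^{-2/3-\ep}$ immediately to the right of $I$. For $x\in I$ with $x>\lambda_{N-2}$ we have $w(x)\le2\inf_{I'}w$. Comparing the integrals of the density over $I^2$ and $I'^2$, we bound the conditional probability by $C(\rho N^{2/3+\ep})^3\lesssim N^{-9/10}$.
\end{proof}

We write $\av\Phi:=\E\Phi(W)$. Inside the bracket, derivatives are taken in the sense of distributions.

\begin{lemma}\label{l.Hermite}
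If $\Phi$ is bounded and invariant, then $|\av{\partial^\alpha\Phi}|\lesssim\|\Phi(W)\|_{L^{6/5}}$. Moreover, $\av{\partial^\alpha\Phi}=0$ unless all rows and columns have even degree in $\alpha$.
\end{lemma}
\begin{proof}
The second claim follows by changing the sign of a row or column. For the first, let $k=|\alpha|$ and list the edges of $\alpha$ with multiplicity as $(i_l,j_l)$, $l\le k$. Let $\He_\alpha$ be the corresponding product of monic Hermite polynomials. Integration by parts and invariance give
$$\av{\partial^\alpha\Phi}=M^{k/2}\av{\Phi P},\qquad P(Y):=\E_{U,V}\He_\alpha(\sqrt M\,UYV^*),$$
where $U,V$ are independent Haar orthogonal matrices. By Wick's formula and H\"older's inequality,
$$\av{P^2}=\sum_{\pi\in S_k}\E\prod_lU_{i_li_{\pi(l)}}V_{j_lj_{\pi(l)}}\le k!\,\E|U_{11}|^k\,\E|V_{11}|^k\lesssim N^{-k}.$$
Gaussian hypercontractivity gives $\|P(W)\|_{L^6}\lesssim N^{-k/2}$, and we conclude by H\"older's inequality.
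\end{proof}

\section{Comparison with the Wishart Ensemble}\label{s.Comparison}
In this section $X$ is admissible. Fix an even Schwartz function $\chi$ whose Fourier transform equals $1$ on $[-1,1]$ and vanishes outside $[-2,2]$. Put
$$\chi_\ell(x):=\ell^{-1}\chi(x/\ell),\qquad\theta_E(s):=\int_{-\infty}^{E-s}\chi_\ell(x)\dd x.$$
Let $\cH$ and $\cF$ be the distribution functions of $\Lambda(X)$ and $s_N(W)$. Then $\E\theta_E(\Lambda(X))=\cH*\chi_\ell(E)$ and $\av{\theta_E(s_N)}=\cF*\chi_\ell(E)$. All estimates below are uniform in $E\in\R$.

\subsection{Iterated replacement}
Let $\Phi=\theta_E(\Lambda)$ and $\psi:=N^{-a/3}$. We have $\|\theta_E^{(k)}\|_\infty\lesssim\ell^{-k}$, and $(\ell\beta)^{-1}\Psi^m\le\psi^m$ for $m\ge1$. By Lemma \ref{l.Derivatives} and the chain rule,
\begin{equation}\label{e.PhiBound}
|\partial^\alpha\Phi|\lesssim\psi^{m(\alpha)}\quad\text{at regular matrices}.
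\end{equation}
All derivatives are bounded everywhere by a power of $N$, so events of negligible probability can be discarded. In expectation there is a further gain.

\begin{lemma}\label{l.Parity}
For admissible $Y$ we have $|\E\,\partial^\alpha\Phi(Y)|\lesssim N^{-o(\alpha)/2}\psi^{m(\alpha)}$.
\end{lemma}
\begin{proof}
Let $I$ be the set of rows of odd degree. The function $\partial^\alpha\Phi$ is odd in each of these rows. We may therefore replace the law of each row $i\in I$ by half the difference between this law and its reflection, and telescope that difference over the entries of the row. This gives a sum over choices of one column $j_i$ for each $i\in I$. In each term, the entry $(i,j_i)$ is integrated against the difference between its law and the reflected law. The other entries are those of an admissible matrix.

Such a difference annihilates polynomials of degree at most two, and its third absolute moment is $O(N^{-3/2})$. Apply Taylor's formula with integral remainder in each of the entries $(i,j_i)$. By Lemma \ref{l.Regular} and \eqref{e.PhiBound}, the term is $O(N^{-3|I|/2}\psi^{m(\alpha')})$, where $\alpha'$ is $\alpha$ with three copies of each edge $(i,j_i)$ added.

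Add these edges one row at a time. A new edge lowers the number of components by at most one, and it can do so only if $j_i$ is one of the $O(1)$ columns already present. Hence the sum of $\psi^{m(\alpha')}$ over all choices is $O(\psi^{m(\alpha)}(N+\psi^{-1})^{|I|})$.
\end{proof}

\begin{proposition}\label{p.Replacement}
Let $J:=\lceil12/a\rceil$. Then
$$\E\Phi(X)=\sum_{j<J}\frac1{j!}\Big(\frac{\kappa\xi}{24}\Big)^j\av{\partial_{11}^4\partial_{22}^4\cdots\partial_{jj}^4\Phi}+O(N^{-\gamma-2a}).$$
\end{proposition}
\begin{proof}
\emph{Step 1.} Order the positions. Let $\mu_e$ be the law of $x_e$, let $\mu$ be the law of an entry of $W$, and put $\nu_e=\mu_e-\mu$. Iterating the telescoping identity $J$ times gives
\begin{equation}\label{e.Telescope}
\bigotimes_e\mu_e=\sum_{|A|\le J}\ \bigotimes_{e\in A}\nu_e\otimes\bigotimes_{e\notin A}\mathrm{Law}(X^A_e).
\end{equation}
Here $X^A=W$ if $|A|<J$. If $|A|=J$, then $X^A$ has Gaussian entries at the positions $e\le\max A$ and the entries of $X$ at the later ones. Every $X^A$ is admissible.

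Let $t_k(e):=M^{-k/2}\E\He_k(q_e)/k!$. For a polynomial $\phi$, the Hermite expansion gives
\begin{equation}\label{e.HermiteExpansion}
\int\phi\,\dd\nu_e=\sum_{k\ge3}t_k(e)\int\phi^{(k)}\dd\mu .
\end{equation}
We have $|t_k(e)|\lesssim\E|x_e|^k+M^{-k/2}\lesssim N^{-3ak}$, and more precisely
\begin{equation}\label{e.Weights}
|t_3|\lesssim N^{-3/2},\qquad |t_k|\lesssim N^{-2}\ \ (k\ge4),\qquad |t_k|\lesssim N^{-2-\gamma-2a}\ \ (k\ge6).
\end{equation}

For each $A$, integrate out the entries outside $A$. By Lemma \ref{l.Regular}, the resulting function of $(x_e)_{e\in A}$ has bounded derivatives on $[-2N^{-3a},2N^{-3a}]^A$. Apply \eqref{e.HermiteExpansion} in each variable to its Taylor polynomial of degree $k_0$ at the origin. On the cube, the derivative $\partial^\alpha$ of the Taylor remainder is $O(N^{-3a(k_0-|\alpha|)_+})$. So the remainder contributes $O(N^{-3ak_0})$ to either side. Choosing $k_0\ge4$ with $3ak_0\ge2J+2$ and summing over $A$, we obtain
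\begin{equation}\label{e.Sum}
\E\Phi(X)=\sum_{|A|\le J}\sum_\alpha t_\alpha\,\E\,\partial^\alpha\Phi(X^A)+O(N^{-2}),\qquad t_\alpha:=\prod_{e\in A}t_{\alpha_e}(e),
\end{equation}
where $\alpha$ has support $A$ and $3\le\alpha_e\le k_0$ on $A$.

There are $O(1)$ isomorphism types of $\alpha$, and a type with $v$ vertices occurs $O(N^v)$ times. The bounds below are products over components. A component with $n$ distinct edges has at most $n+1$ vertices.

\emph{Step 2.} For $|A|=J$ we use Lemma \ref{l.Parity} and \eqref{e.Weights}. An isolated edge of multiplicity three contributes $N^2N^{-3/2}N^{-1/2}\psi=\psi$. An isolated edge of higher multiplicity contributes at most $N^2N^{-2}\psi=\psi$. A component with $n\ge2$ edges contributes at most $N^{n+1-3n/2}\psi\le\psi^{n/2}$. These terms therefore sum to $O(\psi^{J/2})=O(N^{-2})$.

\emph{Step 3.} For $|A|<J$ we use Lemma \ref{l.Hermite}. The expectation is $O(1)$, and it vanishes unless all degrees are even. A component containing a cycle has $n\ge4$ edges and at most $n$ vertices, so it contributes $O(N^{-n/2})=O(N^{-2})$. In a tree, removing leaves one at a time shows that all multiplicities are even. A tree thus contributes $O(N^{1-n})$. An isolated edge of multiplicity at least six contributes $O(N^{-\gamma-2a})$.

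Up to $O(N^{-\gamma-2a})$, only unions of $j$ vertex-disjoint edges of multiplicity four remain. By invariance each has expectation $\av{\partial_{11}^4\cdots\partial_{jj}^4\Phi}$. Their weights $t_\alpha$ sum to $(\sum_et_4(e))^j/j!+O(N^{-1})$, and $\sum_et_4(e)=\kappa\xi/24$.
\end{proof}

\subsection{Evaluation of the Gaussian terms}
Consider the vector fields
$$V_1:=\frac12\sum_ex_e\partial_e,\qquad V_2:=\frac12\sum_e(XX^*X)_e\partial_e.$$
They move each singular value separately. On functions of $s=s_N$ they act as $\frac12s\partial_s$ and $\frac12s^3\partial_s$.

\begin{lemma}\label{l.Loop}
Let $\Phi=\theta(s_N)$, where $\theta'$ is a Schwartz function. If $\alpha$ does not meet row $1$ or column $1$, then
$$\av{\partial_{11}^4\partial^\alpha\Phi}=\Big\langle\partial^\alpha\Big(\frac{12}{N^2}V_1^2+\frac{12}{N\xi}\big(V_2-(1+\xi)V_1\big)\Big)\Phi\Big\rangle+O\Big(\frac{\|\Phi\|_\infty}N+\frac{\|V_1\Phi\|_\infty}{N^2}\Big).$$
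\end{lemma}
\begin{proof}
After relabeling, $\alpha$ also avoids row $2$ and column $2$. For $u,v\in\R^2$, invariance gives
$$\Big\langle\Big(\sum_{i,j\le2}u_iv_j\partial_{ij}\Big)^4\partial^\alpha\Phi\Big\rangle=|u|^4|v|^4\av{\partial_{11}^4\partial^\alpha\Phi}.$$
Put $\square=\partial_{11}\partial_{12}\partial_{22}\partial_{21}$. Comparing the coefficients of $u_1^2u_2^2v_1^2v_2^2$ yields
\begin{equation}\label{e.Polarize}
\av{\partial_{11}^4\partial^\alpha\Phi}=3\av{\partial_{11}^2\partial_{22}^2\partial^\alpha\Phi}+6\av{\square\,\partial^\alpha\Phi}.
\end{equation}

We now use $\av{x_e\Xi}=M^{-1}\av{\partial_e\Xi}$, and bound all error terms by Lemma \ref{l.Hermite}. First,
\begin{equation}\label{e.V1}
2\av{\partial^\alpha V_1\Phi}=\frac1M\sum_e\av{\partial_e^2\partial^\alpha\Phi}+|\alpha|\av{\partial^\alpha\Phi}=N\av{\partial_{11}^2\partial^\alpha\Phi}+O(\|\Phi\|_\infty),
\end{equation}
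because only $O(N)$ edges meet $\alpha$. This holds for any $\alpha$ avoiding row and column $1$.

Next, apply the Leibniz rule to
$$2\av{\partial^\alpha V_2\Phi}=\sum_{i,k,j,l}\av{\partial^\alpha(x_{il}x_{kl}x_{kj}\partial_{ij}\Phi)}.$$
Suppose $\partial^\alpha$ removes $n\ge1$ of the three factors $x$. Then at least $n+1$ indices belong to $\alpha$, and at most $3-n$ are free. Integrating the other factors by parts gives $M^{-(3-n)}$, unless $n=1$ and they are contracted with each other. In that case we get $M^{-1}$ and at most one free index. All these terms are $O(\|\Phi\|_\infty)$. The terms with $n=0$ equal
$$\frac1{M^3}\sum_{i,k,j,l}\av{\partial_{il}\partial_{kl}\partial_{kj}\partial_{ij}\partial^\alpha\Phi}+\frac{M+N+1}{M^2}\sum_e\av{\partial_e^2\partial^\alpha\Phi}.$$
Discarding repeated indices and indices in $\alpha$, we find
\begin{equation}\label{e.V2}
2\av{\partial^\alpha V_2\Phi}=N\xi\av{\square\,\partial^\alpha\Phi}+N(1+\xi)\av{\partial_{11}^2\partial^\alpha\Phi}+O(\|\Phi\|_\infty).
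\end{equation}
Apply \eqref{e.V1} twice to the first term of \eqref{e.Polarize}, and apply \eqref{e.V1} and \eqref{e.V2} to the second.
\end{proof}

\begin{proposition}\label{p.Smooth}
Let $\sfa:=\kappa s_+/(2\sqrt{MN})$ and $\sfb:=\kappa s_+^2/(8MN)$. Then
$$\cH*\chi_\ell(E)=\sum_{j<J}\frac1{j!}\big(-\sfa\,\partial_E+\sfb\,\partial_E^2\big)^j\,\cF*\chi_\ell(E)+O(\delta).$$
\end{proposition}
\begin{proof}
By \eqref{e.Sandwich} and the decay of $\chi$, the bounded quantity $\theta_E(\Lambda)-\theta_E(s_N)$ is negligible unless $|s_N-E|\le\rho/2$ and $s_N-s_{N-1}\le\rho/2$. By Lemma \ref{l.Repulsion}, its $L^{6/5}$ norm for $W$ is $O(N^{-3/4})$. Lemma \ref{l.Hermite} thus allows us to replace $\Phi$ by $\theta_E(s_N)$ on the right side of Proposition \ref{p.Replacement}.

If $|E-s_+|>N^{-2/3+\ep}$, then by \eqref{e.Rigidity} the variable $\theta_E(s_N(W))$ differs from a constant by a negligible amount in $L^{6/5}$. All terms with $j\ge1$ are then negligible in both expansions, and the claim holds.

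Suppose $|E-s_+|\le N^{-2/3+\ep}$. Since $N\ell\ge1$, any fixed product of the operators $N^{-1}V_1$ and $N^{-1}V_2$ maps $\theta_E$ to a function of size $O(1)$. Applying Lemma \ref{l.Loop} repeatedly gives
$$\cH*\chi_\ell(E)=\sum_{j<J}\frac{\av{(\cL^j\theta_E)(s_N)}}{j!}+O(\delta),\qquad\cL:=\frac{\kappa s(s^2-1-\xi)}{4N}\partial_s+\frac{\kappa}{8MN}(s\partial_s)^2.$$
Let $\cL_0=\sfa\partial_s+\sfb\partial_s^2$, and note that $s_+^2-1-\xi=2\sqrt\xi$. The operator $\cL^j-\cL_0^j$ is a sum of terms $p_k(s)N^{-k}\partial_s^k$ with $k\ge1$. Here the polynomials $p_k$ have bounded degrees and coefficients, and $p_k(s_+)=O(N^{-1})$. As $\theta_E'$ is concentrated within distance $\ell$ of $E$,
$$\|(\cL^j-\cL_0^j)\theta_E\|_\infty\lesssim N^{-2/3+\ep}(N\ell)^{-1}\le\delta.$$
We conclude by using $\partial_s\theta_E=-\partial_E\theta_E$.
\end{proof}

\subsection{Decay of the characteristic function}
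Proposition \ref{p.Smooth} only sees frequencies of order at most $\ell^{-1}$. For higher frequencies we expose a sparse random set of entries, on which $\Lambda$ is almost linear.

\begin{proposition}\label{p.Fourier}
The quantity $\E e^{\ii\omega\Lambda(X)}$ is negligible, uniformly in $\ell^{-1}\le|\omega|\le N^{29/20}$.
\end{proposition}
\begin{proof}
Fix a large integer $k_0$. Put $n=N^{3+3\ep}\omega^{-2}$, so that $N^{1/10}\le n\le N^{1+2a}$.

\emph{Step 1.} Let $q_e'$ be independent copies of the $q_e$, and mark each edge independently with probability $nN^{-2}$. Let $S$ be the set of marked edges with
$$|q_e|\le N^{2\ep},\qquad|q_e'|\le N^{2\ep},\qquad|q_e-q_e'|\ge1/2.$$
The Paley-Zygmund inequality gives $\P(|q_e'-t|\ge1/2)\gtrsim1$ uniformly in $t$. So, given $X$, the edges with $|q_e|\le N^{2\ep}$ belong to $S$ independently, with probabilities of order $nN^{-2}$.

With overwhelming probability $X$ is regular and only $O(N^{2-8\ep})$ entries have $|q_e|>N^{2\ep}$. By \eqref{e.Derivatives} we then have $|\partial_e\Lambda|\lesssim N^{-1+\ep}$, so these entries contribute $O(N^{-6\ep})$ to $\sum_e(\partial_e\Lambda)^2\gtrsim N^{-2\ep}$. Chernoff's bound shows that, with overwhelming probability,
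\begin{equation}\label{e.Subset}
\sum_{e\in S}(\partial_e\Lambda(X))^2\gtrsim nN^{-2-2\ep},\qquad|S|\lesssim n,\qquad\deg S\le N^\ep\Big(1+\frac nN\Big)\le n\Psi^2,
\end{equation}
where $\deg S$ is the maximal degree of the graph $S$.

\emph{Step 2.} Condition on $S$, on the entries outside $S$, and on the unordered pairs $\{q_e,q_e'\}$ for $e\in S$. By exchangeability,
$$q_e=\tfrac12(q_e+q_e')+\tfrac12|q_e-q_e'|\,\sigma_e,\qquad e\in S,$$
with independent uniform signs $\sigma_e$. Thus $\Lambda(X)=f(\sigma)=\sum_{B\subset S}\hat f(B)\prod_{e\in B}\sigma_e$. By Markov's inequality we may assume that \eqref{e.Subset} and the event of Lemma \ref{l.Regular}, with $k=k_0$, have overwhelming conditional probability. From now on expectations are over the signs.

Let $D_ef$ be half the difference of the values of $f$ at $\sigma_e=\pm1$, and let $D_A=\prod_{e\in A}D_e$. For $|A|=k\le k_0$, writing $D_Af$ as an integral of a derivative and using \eqref{e.Derivatives}, we get
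$$|D_Af|\lesssim N^{(2\ep-1/2)k}\beta^{-1}\Psi^{m(A)}$$
with overwhelming probability. There are $O(n^m(\deg S)^{k-m})$ sets $A\subset S$ with $k$ edges and $m$ components. So \eqref{e.Subset} gives $\sum_{|A|=k}\Psi^{2m(A)}\lesssim(n\Psi^2)^k$. Note that $N^{4\ep-1}n\Psi^2=N^{9\ep}\beta^2\omega^{-2}$ and $\beta^2\omega^{-2}\le N^{-a}$. By Parseval's identity, for $2\le k\le k_0$,
\begin{equation}\label{e.HighDegree}
\omega^2\sum_B\binom{|B|}k\hat f(B)^2=\omega^2\sum_{|A|=k}\E(D_Af)^2\lesssim N^{9\ep}\big(N^{9\ep-a}\big)^{k-1}\le N^{-a(k-1)/2}.
\end{equation}

For the linear part, \eqref{e.Derivatives} gives, with overwhelming probability,
$$D_ef=\frac{|q_e-q_e'|}{2\sqrt M}\big(\partial_e\Lambda(X)+O(N^{-3/2+3\ep})\big).$$
Hence $|\omega\hat f(\{e\})|\lesssim|\omega|N^{-3/2+3\ep}=o(1)$. Moreover, by \eqref{e.Subset},
$$\omega^2\sum_B|B|\hat f(B)^2=\omega^2\sum_{e\in S}\E(D_ef)^2\gtrsim\omega^2nN^{-3-2\ep}=N^\ep.$$
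By \eqref{e.HighDegree} with $k=2$, the sets with $|B|\ge2$ contribute $o(1)$ to the left side. Therefore
\begin{equation}\label{e.Linear}
\omega^2\sum_{e\in S}\hat f(\{e\})^2\gtrsim N^\ep.
\end{equation}

\emph{Step 3.} Write $f=f_1+f_2+f_3$, where the three parts collect the degrees at most $1$, from $2$ to $k_0-1$, and at least $k_0$. By \eqref{e.HighDegree} and hypercontractivity on the cube \cite[Chapter 9]{OD},
$$\|\omega f_2\|_{L^{k_0}}\lesssim N^{-a/4},\qquad\|\omega f_3\|_{L^2}\lesssim N^{-a(k_0-1)/4}.$$
With $P=\sum_{l<k_0}(\ii\omega f_2)^l/l!$, it follows that
$$\E e^{\ii\omega f}=\E\big[e^{\ii\omega f_1}P\big]+O(N^{-a(k_0-1)/4}).$$
The polynomial $P$ has degree at most $k_0^2$. It has $O(N^{2k_0^2})$ monomials, with coefficients bounded by $\|P\|_{L^1}\lesssim1$. For each monomial $\prod_{e\in B}\sigma_e$, independence and \eqref{e.Linear} give
$$\Big|\E\Big[e^{\ii\omega f_1}\prod_{e\in B}\sigma_e\Big]\Big|\le\prod_{e\in S\setminus B}\big|\cos\big(\omega\hat f(\{e\})\big)\big|\le e^{-cN^\ep}.$$
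Since $k_0$ is arbitrary, the proof is complete.
\end{proof}

\section{Rate of Convergence to the Tracy-Widom Law}\label{s.Rate}
We recall some properties of the limit \cite{TW}. Let $K_{\Ai}$ be the operator on $L^2(r,\infty)$ with kernel $\int_0^\infty\Ai(x+y)\Ai(x'+y)\dd y$. Let $\mathsf q>0$ be the Hastings-McLeod solution of Painlev\'e II, which is asymptotic to $\Ai(r)$ at $+\infty$ and to $\sqrt{|r|/2}$ at $-\infty$. Then
\begin{equation}\label{e.TW}
F_2(r):=\det(I-K_{\Ai})=e^{-\int_r^\infty(x-r)\mathsf q(x)^2\dd x},\qquad F_1(r)^2=F_2(r)\,e^{-\int_r^\infty\mathsf q}.
\end{equation}
In particular $F_1'$ is a positive Schwartz function, and $\log F_1(r)$ is asymptotic to $-|r|^3/24$ at $-\infty$. The derivatives of $\log F_1$ grow polynomially at $-\infty$ and decay faster than exponentially at $+\infty$. We also use Bothner's result \cite{Bothner} that $\log(1-\|K_{\Ai}\|)$ is asymptotic to $-\frac{2\sqrt2}3|r|^{3/2}$ as $r\to-\infty$.

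\subsection{The Wishart ensemble}
\begin{theorem}\label{t.Wishart}
For $N\le M\le C_0N$ we have $\sup_{r\in\R}|F_{M,N}(r)-F_1(r)|\lesssim N^{-2/3}$.
\end{theorem}

For even $N<M$ and $r$ bounded below, this is due to Ma \cite{Ma}. To remove these restrictions we study two consecutive dimensions together.

Fix $d=M-N$. Let $P_n(t)$ be the probability that an $(n+d)\times n$ matrix with standard Gaussian entries has squared norm at most $e^t$. Its ordered squared singular values have density proportional to $\Delta(x)\prod_jw(x_j)$, where $\Delta$ is the absolute value of the Vandermonde determinant and $w(x)=x^{(d-1)/2}e^{-x/2}$.

\begin{lemma}\label{l.LogConcave}
We have $P_n(t)^2\ge P_{n-1}(t)P_{n+1}(t)$.
\end{lemma}
\begin{proof}
Let $x=e^t$. We pass from size $n$ to size $n+1$ by adding a row and then a column. Suppose that, before one of these operations, the squared singular values $x_1,\dots,x_n$ are less than $x$. The conditional probability that the squared norm stays at most $x$ is
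$$\P\Big(\sum_{j\le n}\frac{Z_j^2}{x-x_j}\le1\Big)\qquad\text{or}\qquad\P\Big(\sum_{j\le n}\frac{Z_j^2}{x-x_j}+\frac1x\sum_{j=n+1}^{n+d+1}Z_j^2\le1\Big),$$
respectively, with independent standard Gaussians $Z_j$. Both expressions decrease when an $x_j$ increases or when a new $x_j$ is added.

It therefore suffices to prove the following, for the parameters $d$ and $d+1$: conditionally on all points being at most $x$, the $n$ largest points of the ensemble of size $n+1$ stochastically dominate the ensemble of size $n$. Given the smallest point $x_0$, the density of the former with respect to the latter is proportional to $\prod_j(x_j-x_0)_+$, which is increasing. The density $\Delta(x)\prod_jw(x_j)$, restricted to ordered points in $[0,x]$, is log-supermodular. The FKG inequality \cite{KR} gives the domination. Hence $P_{n+1}/P_n$ is nonincreasing in $n$.
\end{proof}

Let $L_k^d$ be the Laguerre polynomials, and define
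$$u_k(t):=(-1)^k\sqrt{\frac{k!}{(k+d)!}}\;x^{(d+1)/2}e^{-x/2}L_k^d(x),\qquad x=e^t.$$
These functions are orthonormal in $L^2(\R,\dd t)$. With $b_k:=\sqrt{k(k+d)}$, they satisfy
\begin{equation}\label{e.Ladder}
2u_k'=b_ku_{k-1}-b_{k+1}u_{k+1}.
\end{equation}
Let $K(t,t')=\sum_{k<n}u_k(t)u_k(t')$. Computing $(\partial_t+\partial_{t'})K$ from \eqref{e.Ladder} and integrating gives
\begin{equation}\label{e.Kernel}
K(t,t')=\frac{b_n}2\int_0^\infty\big(u_n(t+y)u_{n-1}(t'+y)+u_{n-1}(t+y)u_n(t'+y)\big)\dd y.
\end{equation}

\begin{lemma}\label{l.Product}
Regard $K$ as an operator on $(t,\infty)$. Then
\begin{equation}\label{e.Product}
P_n(t)P_{n+1}(t)=\det(I-K)\Big(g(t)+(Kg)(t)+\int_t^\infty K(t,y)\big((I-K)^{-1}Kg\big)(y)\,\dd y\Big).
\end{equation}
Here $g(+\infty)=1$ and $g'=\alpha_+u_n+\alpha_-u_{n-1}$, with constants $\alpha_\pm=\frac12\sqrt{b_n}\,(1+O(n^{-1}))$.
\end{lemma}
\begin{proof}
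Superimpose independent ensembles of sizes $n$ and $n+1$. By the superposition identity in \cite{FR}, the ordered points $y_1>x_1>y_2>\dots>x_n>y_{n+1}$ of the union have density proportional to $\Delta(x)\Delta(y)\prod_jw(x_j)\prod_jw(y_j)$. In the logarithmic variables $t_j=\log x_j$ and $t_j'=\log y_j$, the density is proportional to $\det[u_k(t_j)]_{k<n}\det[u_k(t_j')]_{k\le n}$.

Consider the space of primitives of linear combinations of $u_0,\dots,u_n$ that vanish at $-\infty$. By \eqref{e.Ladder} it contains $u_0,\dots,u_{n-1}$. It also contains the primitive of $u_0$, which has a positive limit at $+\infty$. So it has a basis $u_0,\dots,u_{n-1},g$ with $g(+\infty)=1$ and $\int gu_k=0$ for $k<n$.

Integrate each $t_j'$ between its neighbors, with $t_1'\le t$. The second determinant becomes a multiple of the determinant of this basis at the points $t,t_1,\dots,t_n$. Andr\'eief's identity then gives
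$$P_n(t)P_{n+1}(t)=\det\begin{pmatrix}\big(\int_{-\infty}^tu_ju_k\big)_{j,k<n}&\big(\int_{-\infty}^tu_jg\big)_{j<n}\\[3pt](u_k(t))_{k<n}&g(t)\end{pmatrix},$$
where the constant is fixed by letting $t\to+\infty$. The first two blocks equal $\delta_{jk}-\int_t^\infty u_ju_k$ and $-\int_t^\infty u_jg$. The Schur complement formula gives \eqref{e.Product}.

By \eqref{e.Ladder}, $\int g'u_k=-\int gu_k'=0$ for $k\le n-2$. So $g'$ has the stated form, with $\alpha_-=\frac12b_n\int gu_n$. Also $\frac12=\int gg'=\alpha_+\int gu_n$. With $I_k=\int u_k$, we obtain
$$\alpha_+\alpha_-=b_n/4,\qquad\alpha_+I_n+\alpha_-I_{n-1}=1.$$
The generating function of the Laguerre polynomials gives
$$\sum_kz^k\int_0^\infty w(x)L_k^d(x)\dd x=2^{(d+1)/2}\,\Gamma\big(\tfrac{d+1}2\big)(1-z^2)^{-(d+1)/2}.$$
Thus $I_k=0$ for odd $k$. For even $k$ we have $I_k>0$ and, by the duplication formula,
$$I_k^2=\frac{2\,\Gamma(\frac{k+1}2)\Gamma(\frac{k+d+1}2)}{\Gamma(\frac k2+1)\Gamma(\frac{k+d}2+1)}=\frac4{b_k}\big(1+O(k^{-1})\big).$$
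This determines $\alpha_\pm$ as claimed.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.Wishart}]
For real $\nu=N+O(1)$, put $b_\nu=\sqrt{\nu(\nu+d)}$ and
$$\mu_\nu=(\sqrt\nu+\sqrt{\nu+d})^2,\quad h_\nu=(\mu_\nu/b_\nu^2)^{1/3},\quad\sigma_\nu=h_\nu^2b_\nu,\quad r_\nu(t)=h_\nu b_\nu(t-\log\mu_\nu).$$
Then $h_N=h$ and $\partial_\nu\log\mu_\nu=1/b_\nu$. Consequently
\begin{equation}\label{e.Drift}
\partial_\nu r_\nu=-h_\nu+O(|r_\nu|/N),\qquad\partial_\nu^2r_\nu=O\big((1+|r_\nu|)N^{-4/3}\big).
\end{equation}
Let $L=(\log N)^{2/5}$ and $r_-=\max(-r,0)$. We write $\mathcal E(r)$ for any quantity bounded by $N^{-2/3}e^{C(1+r_-^2)}$. Such quantities are uniformly $o(1)$ for $r\ge-2L$.

\emph{Step 1.} Let $k=N+O(1)$ and $\nu=k+1/2$, and set $U(y)=\sigma_\nu^{-1/2}u_k(\log(\mu_\nu+\sigma_\nu y))$. The estimates (I1) and (I2) in \cite[Section 3.2]{EK} state that
$$\Big|\frac{\mu_\nu}{\mu_\nu+\sigma_\nu y}U(y)-\Ai(y)\Big|\lesssim N^{-2/3}e^{-y/2},\qquad y\ge0.$$
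They are given for $M/N$ converging to a limit in $[1,\infty)$, and uniformity follows by passing to subsequences. Hence $|U-\Ai|\lesssim N^{-2/3}e^{-y/3}$ for $y\ge0$.

As a function of $x$, the Laguerre function solves Whittaker's equation
$$\partial_x^2u_k=\frac{(x-\mu_\nu)(x-d^2/\mu_\nu)-1}{4x^2}\,u_k.$$
So $U''=(y+O(N^{-2/3}(1+y^2)))U$ for $|y|\le2L$. On $[0,1]$, both $U-\Ai$ and its second derivative are $O(N^{-2/3})$, and therefore so is its first derivative. Gronwall's inequality gives $U(y)-\Ai(y)=\mathcal E(y)$ on $[-2L,0]$.

\emph{Step 2.} Let $|n-N|\le1$. In the variable $r=r_n(t)$, put $A_+=\sigma_n^{-1/2}u_n$ and $A_-=\sigma_n^{-1/2}u_{n-1}$. The corresponding values of $y$ are $r\mp h_n/2+O(N^{-2/3}(1+r^2))$ for $|r|\le N^{1/3}$, and they exceed $4r/5$ for larger $r$. By Step 1, for $r\ge-L-1$,
$$A_\pm(r)=\Ai(r\mp h_n/2)+e^{-r/4}\mathcal E(r).$$
The first-order shifts cancel in $A=\frac12(A_++A_-)$. With $B=\frac12(A_+-A_-)$ we get
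$$A(r)=\Ai(r)+e^{-r/4}\mathcal E(r),\qquad B(r)=N^{1/3}e^{-r/4}\mathcal E(r).$$
In the variable $r$, the kernel \eqref{e.Kernel} becomes
$$K(r,r')=\int_0^\infty\big(A(r+y)A(r'+y)-B(r+y)B(r'+y)\big)\dd y,$$
and $g(r)=1-\int_r^\infty\Ai+\mathcal E(r)$ by Lemma \ref{l.Product}.

Both parts of $K$ are squares of Hilbert-Schmidt operators on $L^2(r,\infty)$. So $K-K_{\Ai}$ has trace norm $\mathcal E(r)$. The same formulas show that $K(r,\cdot)$ and $Kg$ are within $\mathcal E(r)$ of their Airy counterparts, in $L^2(r,\infty)$ and uniformly. Since $\|(I-K_{\Ai})^{-1}\|\le e^{C(1+r_-^2)}$, formula \eqref{e.Product} gives
$$P_nP_{n+1}=F_2(r)\big(1+\mathcal E(r)\big)\big(\mathcal B(r)+\mathcal E(r)\big),$$
where $\mathcal B$ does not depend on $n$ or $d$. Letting $N\to\infty$ and using the known convergence to $F_1$ \cite{Johnstone,RRV}, we find $F_2\mathcal B=F_1^2$. By \eqref{e.TW}, $\mathcal B(r)\ge e^{-C(1+r_-^2)}$. Thus
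\begin{equation}\label{e.Pair}
\log P_n(t)+\log P_{n+1}(t)=2\log F_1(r_n(t))+\mathcal E(r_n(t)).
\end{equation}

\emph{Step 3.} Let $-L\le r\le\log N$, and define $t$ by $e^t=\mu_N\big(1+(r/h-1/2)/b_N\big)$. Then $F_{M,N}(r)=P_N(t)$. By \eqref{e.Drift} we have $r_{N-1/2}(t)=r+O(N^{-2/3}(1+r^2))$, and the function $f(\nu)=\log F_1(r_\nu(t))$ satisfies $f''=\mathcal E(r)$.

Put $e_n=\log P_n(t)-f(n-1/2)$. By \eqref{e.Pair} and Lemma \ref{l.LogConcave},
$$e_n+e_{n+1}=\mathcal E(r)\quad(|n-N|\le1),\qquad e_{n-1}+e_{n+1}-2e_n\le\mathcal E(r)\quad(n=N,N+1).$$
These relations give $-4e_n\le\mathcal E(r)$ for $n=N$ and $n=N+1$. As the sum of these two numbers is $\mathcal E(r)$, we get $e_N=\mathcal E(r)$. Therefore $F_{M,N}(r)=F_1(r)(1+\mathcal E(r))$. The cubic decay of $\log F_1$ gives $F_1(r)\mathcal E(r)=O(N^{-2/3})$. Finally, $F_1(-L)$ and $1-F_1(\log N)$ are negligible, so monotonicity covers the remaining values of $r$.
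\end{proof}

\subsection{Admissible matrices}
\begin{proposition}\label{p.Admissible}
If $X$ is admissible, then uniformly in $r,t\in\R$,
$$\P(T_N\le r+t)=F_{M,N}(r)+\frac{\kappa h^2}2F_1''(r)+O(\delta+|t|).$$
\end{proposition}
\begin{proof}
We may assume $|t|\le1$. By monotonicity and \eqref{e.Rigidity}, we may also assume $|r|\le N^{1/10}$. Put
$$E(r)=s_+\Big(1+\frac{r/h-1/2}{\sqrt{MN}}\Big)^{1/2},\qquad\varsigma=\frac{s_+}{2h\sqrt{MN}},\qquad\cF_0(E)=F_1\Big(\frac{E-E(0)}\varsigma\Big).$$
Then $\varsigma\sim N^{-2/3}$, $\sfa=\kappa h\varsigma$ and $\sfb=\kappa h^2\varsigma^2/2$. We have $F_{M,N}(r)=\cF(E(r))$, and $T_N\le r$ is equivalent to $s_N\le E(r+\kappa h)$. Since $E'(r)=\varsigma(1+O(N^{-2/3}(1+|r|)))$, Theorem \ref{t.Wishart} and monotonicity give $\|\cF-\cF_0\|_\infty\lesssim N^{-2/3}$.

All moments of $\chi$ of positive order vanish, and $\ell/\varsigma\le N^{-1/4}$. So $\cF_0*\chi_\ell-\cF_0$ and its derivatives are negligible. Thus
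$$\cF*\chi_\ell=\cF_0+\mathcal R,\qquad\|\cF_0^{(k)}\|_\infty\lesssim N^{2k/3},\qquad\|\mathcal R^{(k)}\|_\infty\lesssim N^{-2/3}\ell^{-k}.$$
Insert this in Proposition \ref{p.Smooth} at the point $E+\sfa$. Shifting $\mathcal R$ by $\sfa$, or applying $\sfa\partial_E$ or $\sfb\partial_E^2$ to it, produces terms of size $O(N^{-2/3}(N\ell)^{-1})=O(\delta)$. For $\cF_0$, Taylor's formula leaves $\cF_0(E)+\sfb\cF_0''(E)+O(N^{-1})$. Hence
\begin{equation}\label{e.Theta}
\cH*\chi_\ell(E+\sfa)=\Theta(E)+O(\delta),\qquad\Theta:=\cF*\chi_\ell+\sfb\cF_0'',\qquad\|\Theta'\|_\infty\lesssim N^{2/3}.
\end{equation}

We now remove the smoothing. Since $\chi_\ell=\chi_\ell*\chi_{\ell/2}$, \eqref{e.Theta} implies $\|(\cH*\chi_\ell)'\|_\infty\lesssim N^{2/3}+\delta/\ell$. Esseen's smoothing inequality \cite[Section XVI.3]{Feller} with cutoff $\Omega=N^{29/20}$, together with Proposition \ref{p.Fourier}, gives
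$$\|\cH-\cH*\chi_\ell\|_\infty\lesssim\int_{\ell^{-1}\le|\omega|\le\Omega}\frac{|\E e^{\ii\omega\Lambda(X)}|}{|\omega|}\dd\omega+\frac{N^{2/3}+\delta/\ell}\Omega\lesssim\delta.$$
This holds for both $\Lambda^+$ and $\Lambda^-$. By \eqref{e.Sandwich},
$$\P(s_N(X)\le E+\sfa)=\Theta(E)+O(\delta).$$
Taking $X=W$ shows that $\cF=\cF*\chi_\ell+O(\delta)$, so $\Theta=\cF+\sfb\cF_0''+O(\delta)$. It remains to use the bound on $\Theta'$ and the relations
$$E(r+t+\kappa h)=E(r)+\sfa+O\big(\varsigma(|t|+N^{-9/10})\big),\qquad\sfb\cF_0''(E(r))=\frac{\kappa h^2}2F_1''(r)+O(N^{-1}).\qedhere$$
\end{proof}

\section{Generalization to Heavy-Tailed Entries}\label{s.Tails}
\subsection{Proof of Theorems \ref{t.Rate} and \ref{t.Expansion}}
Let $X$ satisfy \eqref{e.A1} and \eqref{e.A2}. Put $p=4+2\gamma$, $u_0=N^{1/2-3a}$ and $\pi_0=C_0u_0^{-p}$. Using independent auxiliary randomness for each entry, choose an event $B_e\supset\{|q_e|>u_0\}$ of probability exactly $\pi_0$. By \eqref{e.A2},
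$$\E[q_e^2\mid B_e]\le u_0^2+\pi_0^{-1}\int_{u_0}^\infty2C_0u^{1-p}\dd u\le2u_0^2.$$
Outside $B_e$ let $\tilde q_e=q_e$. On $B_e$ let $\tilde q_e$ be the conditional mean of $q_e$ plus its conditional standard deviation times an independent uniform sign. Then $\tilde q_e$ has mean $0$ and variance $1$, and
$$|\tilde q_e|\le2u_0,\qquad|\E\tilde q_e^4-\E q_e^4|\lesssim u_0^{4-p}\le N^{-\gamma+4a},\qquad\E\tilde q_e^6\lesssim u_0^{6-p}\le N^{1-\gamma-2a}.$$
So $\widetilde X=M^{-1/2}(\tilde q_e)$ is admissible. Its average fourth cumulant $\tilde\kappa$ satisfies $h|\tilde\kappa-\kappa|\lesssim\delta$. By Proposition \ref{p.Admissible}, the expansion of Theorem \ref{t.Expansion} holds for $\widetilde X$ with error $O(\delta)$, even if we use $\kappa$ in place of $\tilde\kappa$. That proposition also gives
\begin{equation}\label{e.Concentration}
\sup_E\P\big(|s_N(\widetilde X)-E|\le\beta^{-1}\big)\lesssim N^{-1/3+a}+\delta.
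\end{equation}

It remains to bound the probability that exactly one of $s_N(X)$ and $s_N(\widetilde X)$ is at most $E$. This requires some $B_e$ to occur. Since $MN\pi_0\lesssim N^{-\gamma+16a}$, the probability that two of them occur is $O(N^{-2\gamma+32a})=O(\delta)$. Let $c_0=(10C_1)^{-1}$. We discard the event that some $|q_e|$ exceeds $c_0\sqrt N$, which produces the sum in Theorem \ref{t.Expansion}.

Suppose now that only $B_e$ occurs. Let $X^e$ be $\widetilde X$ with the entry $e$ resampled independently. It has the law of $\widetilde X$ and is independent of $B_e$. Both $X$ and $\widetilde X$ differ from $X^e$ in that entry alone, by at most $2c_0$. If $X^e$ is regular, the last claim of Lemma \ref{l.Derivatives} shows that the event in question forces $|s_N(X^e)-E|\le\beta^{-1}$. By Lemma \ref{l.Regular} and \eqref{e.Concentration}, the total probability of these cases is at most
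$$CMN\pi_0\big(N^{-1/3+a}+\delta\big)\lesssim N^{-\gamma+16a}\big(N^{-1/3+a}+\delta\big)\lesssim\delta.$$
This proves Theorem \ref{t.Expansion} with $c=a/4$.

By \eqref{e.A2}, the sum in Theorem \ref{t.Expansion} is $O(N^{-\gamma})$, and $\kappa h^2=O(N^{-2/3})$. Theorem \ref{t.Rate} now follows from Theorem \ref{t.Wishart}. \qed

\subsection{Proof of Corollary \ref{c.Sharp}}
(i) Sufficiency is Theorem \ref{t.Rate}. Conversely, suppose that some sequences $\mu_N,\sigma_N$ achieve the distance $O(N^{-\gamma})$. Since $\E q^4<\infty$, the variable $T_N$ converges to $\TW$ \cite{DY,Yang}. By convergence of types, $\sigma_N\sim N^{-2/3}$ and $\mu_N=\lambda_++O(N^{-2/3})$. As $\lambda_+\le4$, it follows that $\P(\lambda_N>5)\lesssim N^{-\gamma}$. But $\lambda_N\ge\max_eq_e^2/M$, so
$$1-\big(1-\P(|q|>\sqrt{5M})\big)^{MN}\lesssim N^{-\gamma}.$$
Hence $\P(|q|>\sqrt{5C_0N})\lesssim N^{-2-\gamma}$ for all large $N$, which is the stated tail bound.

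(ii) If $\E|q|^{16/3}<\infty$, Theorem \ref{t.Expansion} applies with $\gamma=2/3$, and its right side is $o(h^2)$. Suppose that $D_N=o(N^{-2/3})$. Then $\P(T_N\le r)=F_1(A_Nr+B_N)+o(h^2)$ uniformly in $r$, for some $A_N>0$ and $B_N$. Theorem \ref{t.Rate} at $r=0$ and $r=1$ shows that $A_N-1$ and $B_N$ are $O(h^2)$. Therefore, for each fixed $r$,
$$F_{M,N}(r)+\frac{\kappa h^2}2F_1''(r)=F_1(r)+\big((A_N-1)r+B_N\big)F_1'(r)+o(h^2).$$
Assume that this holds for two laws with fourth cumulants $\kappa\ne\kappa'$. Subtract the two relations, divide by $h^2$ and pass to a subsequence. We obtain $F_1''(r)=(Ar+B)F_1'(r)$ for some constants $A,B$. Then $\log F_1'$ is a polynomial of degree at most two, which contradicts the cubic decay of $\log F_1$.

(iii) Theorem \ref{t.Expansion} applies with $\gamma=1/3$, and its right side is $o(h)$. With Theorem \ref{t.Wishart}, this gives $\dk(T_N,\TW)=o(h)$. The classical statistic is $T_N+(\kappa-\frac12)h$, so its distribution function is $F_1-(\kappa-\frac12)hF_1'+o(h)$, uniformly on $\R$. Since $\kappa-\frac12=\E q^4-\frac72$, the claim follows. \qed

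\end{document}
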